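\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage{fullpage}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\np}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\dv}{div}

\title{Singular sets of weak solutions of the energy-critical wave maps equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{wave maps; weak solution; partial regularity; bubbling}

\begin{document}

\begin{abstract}
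We determine how large the singular set of a finite energy weak wave map
from $\R^{1+2}$ to $\Sp^2$ can be. For every compact nowhere dense set of
times $K$ we construct a weak solution which is discontinuous and concentrates
energy at every point of $K\times\R^2$. It satisfies the energy inequality,
and its energy is arbitrarily close to the threshold $4\pi$.
The condition on $K$ is necessary. In particular, partial regularity fails:
the singular set can have positive space-time measure.
Under the local energy inequality, on the other hand, the concentration set has zero length.
We show that this bound is also sharp, even for solutions which have smooth
initial data and conserve the stress-energy tensor.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{General setting}
This paper concerns weak solutions of the equation for wave maps
$u:[0,1]\times\R^2\to\Sp^2\subset\R^3$,
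\begin{equation}\label{eq:wm}\tag{WM}
\Box u+q(u)u=0,\qquad \Box:=\partial_t^2-\Delta,\qquad q(u):=|\partial_tu|^2-|\nabla u|^2 .
\end{equation}
Write $\partial u:=(\partial_tu,\nabla u)$ and
\[
e(u):=\tfrac12|\partial u|^2,\qquad E(u(t);B):=\int_Be(u)(t,x)\ud x,\qquad E(u(t)):=E(u(t);\R^2).
\]
Smooth solutions satisfy $\partial^\alpha T_{\alpha\beta}=0$, where
$T_{\alpha\beta}:=\partial_\alpha u\cdot\partial_\beta u-\frac12\eta_{\alpha\beta}q(u)$
is the stress-energy tensor and $(\eta_{\alpha\beta})=\mathrm{diag}(1,-1,-1)$.
For $\beta=0$ this is the local energy identity
\begin{equation}\label{eq:lei}
\partial_te(u)=\dv(\partial_tu\cdot\nabla u).
\end{equation}
The energy is invariant under the scaling of the equation. The least energy
of a nonconstant harmonic map $\R^2\to\Sp^2$ is $4\pi$.

A \emph{weak wave map} is a map $u:[0,1]\times\R^2\to\Sp^2$ with
$\partial u\in L^\infty_tL^2_x$ which solves \eqref{eq:wm} in the sense of distributions.
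By the equation, $t\mapsto\partial u(t)\in L^2$ has a weakly continuous
representative, and we always work with this one.
Weak wave maps satisfying the energy inequality $E(u(t))\le E(u(0))$ exist for all finite energy data.
This is due to Shatah \cite{Sh}, and to M\"uller and Struwe \cite{MS} for general compact targets.
For smooth data of energy less than $4\pi$, the solution stays smooth by the theorem of
Sterbenz and Tataru \cite{ST}, and a smooth solution is unique among weak ones satisfying the
energy inequality by a theorem of Struwe \cite{St99}.
Above this threshold singularities occur, as shown by Krieger, Schlag and Tataru \cite{KST},
Rodnianski and Sterbenz \cite{RS}, and Rapha\"el and Rodnianski \cite{RR}.

The problem of \emph{partial regularity} is to decide whether the singular set of a weak wave map
has to be small. Two is the only space dimension in which the answer is not
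already available. In dimension one, finite energy implies continuity. In dimension three,
the everywhere discontinuous harmonic maps of Rivi\`ere \cite{Ri} are static weak solutions in a ball.
In dimension two, static weak solutions are smooth by the theorem of H\'elein \cite{He}.
Related equations suggest a positive answer. The harmonic map flow of surfaces has
weak solutions with finitely many singular points \cite{St85}. The singular set has zero length for stationary
harmonic maps of three variables \cite{Ev,Be} and for suitable weak solutions of the Navier--Stokes
equations \cite{CKN}.

As far as we know, the singular wave maps in $\R^{1+2}$ constructed so far have only isolated singular points.
This includes the recent bubble trees of Jendrej and Krieger \cite{JK} and
Krieger and Palacios \cite{KP}, and the smooth solutions of Colbrook \cite{Co},
which concentrate at the scale $e^{-1/(T-t)}$.
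The work closest to ours is that of Jendrej, Lawrie and Rodriguez \cite{JLR}.
They construct blow-up solutions with prescribed radiation, and join two of them into a weak solution
whose bubble collapses and immediately expands again. This solution is discontinuous at one point.
They also ask what such continuations say about nearby regular solutions.
For the harmonic map flow, the reappearance of a bubble was discovered by Topping \cite{To}
and by Bertsch, Dal Passo and van der Hout \cite{BDH}.

\subsection{Main results}
For a weak wave map $u$ and a point $(t_0,x_0)\in(0,1)\times\R^2$ we set
\[
\Theta_u(t_0,x_0):=\lim_{\rho\to0^+}\ \sup_{|t-t_0|<\rho}E(u(t);B(x_0,\rho)),
\qquad \Sigma(u):=\{\Theta_u>0\}.
\]
We call $\Sigma(u)$ the \emph{concentration set}. We say that $z$ is a \emph{bubbling point}
if $\Theta_u(z)\ge4\pi$ and the essential range of $u$ on every neighbourhood of $z$ is the whole sphere.
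No representative of $u$ is continuous at such a point. Let $\np:=(0,0,1)$.

\begin{mainthm}\label{thm:large}
Let $K\subset(0,1)$ be compact and nowhere dense, and let $\varepsilon>0$.
There exists a weak wave map $u$ such that $(u(0)-\np,\partial_tu(0))\in H^2\times H^1$,
\[
E(u(t))\le E(u(0))<4\pi+\varepsilon\qquad\text{for all }t\in[0,1],
\]
and every point of $K\times\R^2$ is a bubbling point of $u$.
\end{mainthm}

\begin{mainthm}\label{thm:line}
Let $K\subset(0,1)$ be compact and nowhere dense, and let $\varepsilon>0$.
There exists a weak wave map $u$, equal to $\np$ for large $|x|$, with $E(u(0))<4\pi+\varepsilon$
and the following properties.
\begin{enumerate}
\item $u$ is smooth outside $K\times\{0\}$, and every point of $K\times\{0\}$ is a bubbling point.
\item $E(u(t))=E(u(0))-4\pi\one_K(t)$ for all $t\in[0,1]$.
\item $u$ is the limit, in $C^\infty_{\mathrm{loc}}$ outside $K\times\{0\}$, of smooth wave maps on
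$[0,1]\times\R^2$ whose initial data converge in $C^\infty$.
\item If $K$ has measure zero, then $\partial^\alpha T_{\alpha\beta}=0$ in the sense of distributions.
\end{enumerate}
\end{mainthm}

Both results are optimal, in view of the following elementary upper bounds.

\begin{proposition}\label{prop:upper}
Let $u$ be a weak wave map.
\begin{enumerate}
\item The projection of $\Sigma(u)$ on the time axis is meagre.
\item If $u$ satisfies the local energy inequality $\partial_te(u)\le\dv(\partial_tu\cdot\nabla u)$
in the sense of distributions, then $\Sigma(u)$ has zero one-dimensional Hausdorff measure.
\end{enumerate}
\end{proposition}

Theorem~\ref{thm:large} and Proposition~\ref{prop:upper}(1) give a characterization:
\emph{a compact subset of $(0,1)\times\R^2$ is contained in the concentration set of some weak wave map
if and only if its projection on the time axis is nowhere dense.}
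Since the measure of $K$ can be arbitrarily close to $1$, the singular set can fill
any proportion less than one of the space-time volume.

Proposition~\ref{prop:upper}(2) is the counterpart of the bounds in \cite{Ev,Be,CKN}.
By Theorem~\ref{thm:line}, every compact null subset of the time axis occurs,
including those of Hausdorff dimension one. Theorem~\ref{thm:line} also shows that limits of
smooth wave maps can be singular at a set of times of positive measure.
The constant $4\pi$ in it cannot be lowered, by \cite{ST,St99}.

We mention two limitations. We do not know whether the data in Theorem~\ref{thm:large}
can be taken smooth. Also, Proposition~\ref{prop:upper} only bounds the concentration set;
we make no claim about the regularity of an arbitrary weak solution outside this set.

\subsection{Structure of the proof}
In Section~\ref{sec:scale} we construct co-rotational solutions with an exactly prescribed scale $\lambda(t)\ge0$,
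which may vanish on any closed set. We treat the radius as the evolution variable,
a device familiar from control theory in one space dimension, see \cite{Zu}.
The function $\lambda$ is then the Cauchy datum on the axis, and the equation
produces the radiation needed to drive the bubble. This yields Theorem~\ref{thm:line}.
It also yields a model solution in which a bubble is born at time $-1$, dies at time $1$,
and is accompanied by arbitrarily small radiation.

To prove Theorem~\ref{thm:large} we insert infinitely many small copies of this model,
at different places and in disjoint time intervals. Inserting singularities one after another
with summable errors is the scheme of Rivi\`ere \cite{Ri}.
The obstacle in the hyperbolic setting is that each insertion emits waves, in both directions of time,
which pass through the bubbles already present. An arbitrarily small wave may prevent a bubble from collapsing.

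We therefore require each correction to vanish near all the previous points of birth and death.
In Section~\ref{sec:free} we study when the linearized equation can be solved under such constraints.
We use a compactness--uniqueness argument of the kind used in \cite{BLR}.
In Section~\ref{sec:insert} we insert one bubble. We first make the solution constant near the chosen point,
which can be done by a perturbation that is small in $H^2\times H^1$, and then glue in the model.
In Section~\ref{sec:conclusion} we iterate and pass to the limit.

Appendix~\ref{sec:upper} contains the proof of Proposition~\ref{prop:upper},
and Appendix~\ref{sec:cauchy} the Cauchy theory that we need.

\subsection{Notation}
We write $I:=[0,1]$, $z=(t,x)$, $r=|x|$ and $v[t]:=(v(t),\partial_tv(t))$.
The Dirac mass at $x\in\R^2$ is $\delta_x$.
We fix a smooth nonincreasing function $\chi$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
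For $\R^3$-valued functions we use the spaces
\[
\cH:=H^2(\R^2)\times H^1(\R^2),\qquad Y:=L^1(I;H^1),\qquad
X:=\{v\in C(I;H^2)\cap C^1(I;H^1):\Box v\in Y\},
\]
with $\|v\|_X:=\|v[0]\|_{\cH}+\|\Box v\|_Y$.

\section{Solutions with a prescribed scale}\label{sec:scale}

\subsection{Solving from the axis}
For $u=(\frac xr\sin\varphi,\cos\varphi)$ with $\varphi=\varphi(t,r)$,
equation \eqref{eq:wm} becomes, for $r>0$,
\begin{equation}\label{eq:corot}
\partial_r^2\varphi+\frac1r\partial_r\varphi-\partial_t^2\varphi=\frac{f(\varphi)}{r^2},
\qquad f(\varphi):=\tfrac12\sin2\varphi .
\end{equation}
Let $Z\subset\R$ be closed. Choose a smooth function $\sigma:\R\to[0,1]$ with bounded derivatives
which vanishes exactly on $Z$. Put $\lambda_0:=e^{-1/\sigma}$, extended by $0$ on $Z$. For $j\ge1$ and
$0<\kappa\le\frac12$ we have
$|\lambda_0^{(j)}|\le C_j\sigma^{-2j}\lambda_0\le C_{j,\kappa}\lambda_0^{1-\kappa}$.
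Given $0<\mu\le1$ and $0\le\nu\le1$, set
\[
\lambda(t):=\mu(\lambda_0(t)+\nu),\qquad Q(t,r):=2\arctan\frac{\lambda(t)}r .
\]
Throughout this section $0<r\le10$, and the constants $C$ do not depend on $\mu$ or $\nu$.

The function $Q$ solves $\partial_r^2Q+r^{-1}\partial_rQ=r^{-2}f(Q)$.
We have $|\lambda^{(j)}|\le C_{j,\kappa}\mu^\kappa\lambda^{1-\kappa}$, and by homogeneity
$|\partial_\lambda^nQ|\le C_n(r+\lambda)^{-n}$.
Now $\partial_t^jQ$ is a sum of terms $\partial_\lambda^nQ\,\lambda^{(j_1)}\cdots\lambda^{(j_n)}$ with all $j_i\ge1$.
Using the exponent $\kappa/n$ in each factor, we obtain
\begin{equation}\label{eq:Q}
|\partial_t^jQ|\le C_{j,\kappa}(\mu/r)^\kappa\qquad(j\ge1,\ 0<\kappa\le\tfrac12).
\end{equation}

\begin{proposition}\label{prop:axis}
Equation \eqref{eq:corot} has a smooth solution $\varphi_{\mu,\nu}=Q+g$ on $\R\times(0,10]$ such that
\begin{equation}\label{eq:g}
|\partial_t^jg|+r|\partial_r\partial_t^jg|\le C_j\mu^{1/2}r^{3/2}\qquad(j\ge0).
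\end{equation}
Moreover, $\varphi_{\mu,0}(t,r)=0$ if $[t-r,t+r]\subset Z$, and
$\varphi_{\mu,\nu}\to\varphi_{\mu,0}$ in $C^\infty_{\mathrm{loc}}(\R\times(0,10])$ as $\nu\to0$.
\end{proposition}

\begin{proof}
With $g=r^{-1/2}h$, the equation reads $\partial_r^2h-\partial_t^2h=G(h)$, where
\[
G(h):=r^{1/2}\partial_t^2Q+r^{-3/2}\big(f(Q+r^{-1/2}h)-f(Q)\big)-\tfrac14r^{-2}h .
\]
We solve $h=\cT G(h)$, where
\[
\cT G(t,r):=\frac12\int_0^r\int_{t-r+\rho}^{t+r-\rho}G(s,\rho)\ud s\ud\rho .
\]
For $0<\kappa\le\frac12$ put $a:=\frac52-\kappa\ge2$ and $\|h\|_\kappa:=\sup r^{-a}|h|$. Then
\begin{equation}\label{eq:T}
|G|\le r^{a-2}\quad\Longrightarrow\quad
|\cT G|\le\frac{r^a}{a(a-1)}\le\frac{r^a}2,\qquad|\partial_r\cT G|\le r^{a-1}.
\end{equation}
Since $|f'-\frac14|\le\frac54$, we have $|G(h)-G(\tilde h)|\le\frac54r^{-2}|h-\tilde h|$.
Hence $h\mapsto\cT G(h)$ has Lipschitz constant at most $\frac58$ for each norm $\|\cdot\|_\kappa$.
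By \eqref{eq:Q}, $\|\cT G(0)\|_\kappa\le C_\kappa\mu^\kappa$. Thus the iterates
$h_0:=0$, $h_{n+1}:=\cT G(h_n)$ converge to a fixed point $h$, which is the only continuous one with
$\|h\|_{1/2}<\infty$.

We claim that $\|\partial_t^jh_n\|_\kappa\le C_{j,\kappa}\mu^\kappa$ for all $j$ and $\kappa$, uniformly in $n$.
For $j=0$ this has just been shown. Let $j\ge1$, assume the claim for lower orders, and put $g_n:=r^{-1/2}h_n$.
By the chain rule,
\[
\partial_t^j\big(f(Q+g_n)-f(Q)\big)-f'(Q+g_n)\partial_t^jg_n
\]
is bounded by a finite sum of products of the following form. One factor is $|\partial_t^ig_n|$ with $0\le i<j$.
Each of the others is a constant, or $|\partial_t^lQ|$ with $l\ge1$, or $|\partial_t^lg_n|$ with $l<j$.
If there are $k$ nonconstant factors, we apply \eqref{eq:Q} and the induction hypothesis with exponent $\kappa/k$,
and find that the product is at most $Cr^2(\mu/r)^\kappa$. Since $\cT$ commutes with $\partial_t$,
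\eqref{eq:T} gives
\[
\|\partial_t^jh_{n+1}\|_\kappa\le\tfrac58\|\partial_t^jh_n\|_\kappa+C_{j,\kappa}\mu^\kappa,
\]
which proves the claim. By interpolation, all the time derivatives of $h_n$ converge uniformly.
Taking $\kappa=\frac12$ and using both bounds in \eqref{eq:T}, we get \eqref{eq:g}.
Higher derivatives in $r$ are then given by the equation.

If $\nu=0$ and $[t-r,t+r]\subset Z$, every iterate vanishes at $(t,r)$. Finally,
by \eqref{eq:g} and the equation, the functions $h$ form a relatively compact family in
$C^\infty_{\mathrm{loc}}$ as $\nu\to0$. By dominated convergence each limit is the fixed point for $\nu=0$.
\end{proof}

Let $M^{\mu,\nu}:=(\frac xr\sin\varphi_{\mu,\nu},\cos\varphi_{\mu,\nu})$ and $M^\mu:=M^{\mu,0}$.

\begin{lemma}\label{lem:model}
The following statements hold on $\R\times B(0,10)$.
\begin{enumerate}
\item For $\nu>0$, $M^{\mu,\nu}$ is a smooth wave map. The map $M^\mu$ is smooth outside
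$\partial Z\times\{0\}$, and $M^{\mu,\nu}\to M^\mu$ in $C^\infty_{\mathrm{loc}}$ outside $Z\times\{0\}$ as $\nu\to0$.
\item We have
\begin{equation}\label{eq:density}
\Big|e(M^{\mu,\nu})-\frac{4\lambda^2}{(r^2+\lambda^2)^2}\Big|\le C\mu^{1/2}r^{-1/2},\qquad
|\partial_tM^{\mu,\nu}\cdot\nabla M^{\mu,\nu}|\le Cr^{-5/4}.
\end{equation}
\item In the sense of distributions, $M^\mu$ solves \eqref{eq:wm} and
\begin{equation}\label{eq:defect}
\partial_t\big(e(M^\mu)-4\pi\one_{\R\setminus Z}(t)\,\delta_0\big)=\dv(\partial_tM^\mu\cdot\nabla M^\mu).
\end{equation}
\item Every point of $\partial Z\times\{0\}$ is a bubbling point of $M^\mu$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Over the interior of $Z$, the map $M^\mu$ equals $\np$ near the axis. It remains to consider a time interval
on which $\lambda\ge c>0$. There
\[
M^{\mu,\nu}=\cos g\,\frac{(2\lambda x,\,r^2-\lambda^2)}{r^2+\lambda^2}+\sin g\;\mathbf b,
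\qquad\mathbf b:=\Big(\frac xr\cos Q,-\sin Q\Big),
\]
and $|\partial_t^j\mathbf b|+r|\nabla\partial_t^j\mathbf b|$ is bounded for each $j$.
By \eqref{eq:g}, every time derivative of $M=M^{\mu,\nu}$ is Lipschitz, with bounds depending only on its order and on $c$.
So the equations
\[
\Delta\partial_t^jM=\partial_t^{j+2}M+\partial_t^j(q(M)M)\qquad(j\ge0)
\]
hold across the axis, and their right-hand sides are bounded. Interior elliptic estimates give
$C^{1,1/2}$ bounds in $x$ for all $\partial_t^jM$, and then $C^{k,1/2}$ bounds by induction on $k$.
This proves smoothness, and also convergence, since the bounds are uniform in $\nu$.

(2) We have $2e=(\partial_t\varphi)^2+(\partial_r\varphi)^2+r^{-2}\sin^2\varphi$ and
$|\partial_rQ|=r^{-1}\sin Q=2\lambda/(r^2+\lambda^2)\le1/r$.
It suffices to use \eqref{eq:g}, and \eqref{eq:Q} with $\kappa=\frac14$.

(3) The map $M^\mu$ is bounded, it is smooth off the axis, and $\partial M^\mu\in L^\infty_tL^2_x$ by (2).
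Multiply a test function by $1-\chi(r/\rho)$. Since $\|\nabla(\chi(r/\rho))\|_{L^2(\R^2)}$ does not depend on $\rho$,
the resulting error in \eqref{eq:wm} is bounded by the local space-time $L^2$ norm of $\nabla M^\mu$
on $\{r\le2\rho\}$, which tends to $0$ with $\rho$. Next, for $\lambda>0$,
\begin{equation}\label{eq:ball}
\int_{B(0,\rho)}\frac{4\lambda^2}{(r^2+\lambda^2)^2}\ud x=\frac{4\pi\rho^2}{\rho^2+\lambda^2}.
\end{equation}
By \eqref{eq:density} and dominated convergence, for each $t$ we have, in the sense of measures,
\begin{equation}\label{eq:limit}
e(M^{\mu,\nu})(t)\rightharpoonup e(M^\mu)(t)+4\pi\one_Z(t)\,\delta_0\qquad(\nu\to0),
\end{equation}
while the fluxes converge in $L^1_{\mathrm{loc}}$. Passing to the limit in \eqref{eq:lei} gives \eqref{eq:defect}.

(4) Near $t_0\in\partial Z$ there are times at which $\lambda$ is positive and arbitrarily small.
So $\Theta_{M^\mu}(t_0,0)=4\pi$ by \eqref{eq:density} and \eqref{eq:ball}.
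At such times $M^\mu$ is continuous, and $\varphi$ passes from $\pi$ at $r=0$
to $2\arctan(\lambda/\rho)+O(\rho^{3/2})$ at $r=\rho$.
Hence the essential range on any neighbourhood of $(t_0,0)$ is $\Sp^2$.
\end{proof}

\subsection{Extension to the plane}\label{ssec:extension}
Assume that $0\notin Z$. In the region $\{t\in I,\ r\ge1+t\}$, equation \eqref{eq:corot} is a one-dimensional
wave equation with smooth bounded coefficients and a globally Lipschitz nonlinearity.
We solve it there with the data $\chi(r/4)\varphi_{\mu,\nu}[0]$. The solution is smooth and depends continuously on
the data in $C^\infty$. It equals $\varphi_{\mu,\nu}$ for $2\le r\le3$ and vanishes for $r\ge9$.
We thus obtain maps
\[
u^{\mu,\nu}:I\times\R^2\to\Sp^2
\]
which equal $M^{\mu,\nu}$ for $r\le3$, equal $\np$ for $r\ge9$, and solve \eqref{eq:wm}.
By \eqref{eq:Q}, \eqref{eq:g}, \eqref{eq:density} and \eqref{eq:ball},
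\begin{equation}\label{eq:E0}
E(u^{\mu,\nu}(0))\le4\pi+C\mu^{1/2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Take $Z=K$, so that $\partial Z=K$. Let $u:=u^{\mu,0}$, with $\mu$ so small that \eqref{eq:E0} gives the energy bound.
Statements (1) and (3) follow from Lemma~\ref{lem:model}.
For $\nu>0$ the energy of $u^{\mu,\nu}$ is constant in time, so \eqref{eq:limit} gives (2).
If $K$ has measure zero, then (2) shows that the norms of $\partial u^{\mu,\nu}$ in $L^2(I\times\R^2)$
converge to the norm of $\partial u$. These functions also converge almost everywhere, hence strongly in $L^2$.
We can therefore pass to the limit in $\partial^\alpha T_{\alpha\beta}=0$.
\end{proof}

\section{Corrections vanishing near finitely many points}\label{sec:free}

\subsection{Removing the constraint}
It is convenient to work with wave maps into the cylinder $\Sp^2\times\R$, identified with $\R^3\setminus\{0\}$.
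Fix a smooth function $\vartheta$ which vanishes near $0$ and equals $1$ on $[\frac12,\infty)$.
For $\R^3$-valued $U$ set
\[
\cP(U):=\Box U-N(U),\qquad
N(U):=\vartheta(|U|)\,\frac{2(U\cdot\partial^\alpha U)\partial_\alpha U-q(U)U}{|U|^2}.
\]
If $U=e^su$ is smooth, with $|u|=1$ and $e^s>\frac12$, a direct computation gives
\begin{equation}\label{eq:cylinder}
\cP(U)=e^s\big((\Box s)u+\Box u+q(u)u\big),
\end{equation}
and $\Box u+q(u)u$ is orthogonal to $u$. The operator $\cP$ commutes with rotations of $\R^2$ and of $\R^3$.

A \emph{diamond} is a set
\[
D(z_0,\rho):=\{(t,x):|t-t_0|+|x-x_0|<\rho\}
\]
whose closure lies in $(0,1)\times\R^2$. Its \emph{base} is $\{t_0\}\times B(x_0,\rho)$.
For such a diamond $D$ we put $\cH_D:=(H^2\times H^1)(B(x_0,\rho))$, and we denote by $\gamma_Dv\in\cH_D$
the restriction of $v[t_0]$. Two diamonds are \emph{unrelated} if no light ray meets the closures of both bases.

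Let $L_U$ be the linearization of $\cP$ at $U$. An operator is \emph{admissible} if it is
either $L_U$ for some $U\in\np+X$, or $\Box+A^\alpha\partial_\alpha+A$ with matrix
coefficients in $C_c^\infty(I\times\R^2)$. The next lemma is proved in Appendix~\ref{sec:cauchy}.

\begin{lemma}\label{lem:cauchy}
The map $\cP:\np+X\to Y$ is of class $C^1$. Moreover, for every admissible $L$ the following statements hold.
\begin{enumerate}
\item For $t_0\in I$, the map $v\mapsto(v[t_0],Lv)$ is an isomorphism from $X$ to $\cH\times Y$.
\item If $v\in X$, $Lv=0$ in a diamond $D$, and $\gamma_Dv=0$, then $v=0$ in $D$.
Likewise, if $U,V\in\np+X$, $\cP(U)=\cP(V)$ in $D$, and $\gamma_DU=\gamma_DV$, then $U=V$ in $D$.
\item Let $D$ be a diamond, $t_0\in I$, and $B\subset\R^2$ a closed disc. Assume that no light ray meets both
$\{t_0\}\times B$ and the closed base of $D$. Then the map $v[t_0]\mapsto\gamma_Dv$, for $v\in\ker L$, is compact
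on the subspace of $\cH$ consisting of data supported in $B$.
\item If $U\in\np+X$ satisfies $\cP(U)=0$ and $|U|>\frac12$ in an open set, then $u=U/|U|$
satisfies \eqref{eq:wm} and \eqref{eq:lei} there.
\end{enumerate}
\end{lemma}

\subsection{Free families}
A \emph{family} $\cD$ is a finite set of diamonds with disjoint closures. We use the same letter for their union.
Let $X_\cD\subset X$ and $Y_\cD\subset Y$ be the closed subspaces of functions vanishing on $\cD$,
and let $\gamma_\cD:=(\gamma_D)_{D\in\cD}$.

\begin{lemma}\label{lem:equiv}
For an admissible operator $L$ and a family $\cD$, the following conditions are equivalent:
\begin{enumerate}
\item[(a)] $L:X_\cD\to Y_\cD$ is onto;
\item[(b)] $\gamma_\cD:\ker L\to\prod_{D\in\cD}\cH_D$ is onto.
\end{enumerate}
If they hold, both maps have bounded linear right inverses.
\end{lemma}

\begin{proof}
Assume (a). Given $b_D\in\cH_D$, extend it to the plane to find $v_D\in\ker L$ with $\gamma_Dv_D=b_D$.
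Let $\zeta_D$ be cut-off functions with disjoint supports such that $\zeta_D=1$ on $D$, and put $v:=\sum\zeta_Dv_D$.
Then $Lv\in Y_\cD$, so $Lv=Lw$ for some $w\in X_\cD$. The function $v-w\in\ker L$ has the required data.

Assume (b). Since $\ker L$ is isomorphic to the Hilbert space $\cH$, the map $\gamma_\cD$ has a bounded right inverse $R$.
For $G\in Y_\cD$, solve $Lv=G$ with $v[0]=0$. Then $v-R\gamma_\cD v$ solves the same equation,
and it belongs to $X_\cD$ by Lemma~\ref{lem:cauchy}(2).
\end{proof}

When these conditions hold, we say that $\cD$ is \emph{free} for $L$.
By (b), a single diamond is always free.
By (a), freeness does not depend on the coefficients of $L$ inside $\cD$.
The next three lemmas allow us to shrink, add and split diamonds.

\begin{lemma}\label{lem:replace}
Let $\cD$ be free for $L$ and let $D\in\cD$. Let $\cD'$ be a family contained in $D$, which is free for
some admissible $L'$ coinciding with $L$ in $D$. Then $(\cD\setminus\{D\})\cup\cD'$ is free for $L$.
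In particular, $D$ can be replaced by any smaller diamond.
\end{lemma}

\begin{proof}
Let $G\in Y$ vanish on the new family, and take $v\in X_{\cD'}$ with $L'v=G$.
Let $\zeta$ be a cut-off function equal to $1$ on $D$ and to $0$ on the other diamonds of $\cD$.
Then $G-L(\zeta v)\in Y_\cD$, so this function equals $Lw$ for some $w\in X_\cD$.
The function $\zeta v+w$ vanishes on the new family, and $L(\zeta v+w)=G$.
\end{proof}

\begin{lemma}\label{lem:add}
Let $\cD$ be free for $L$. Let $D$ be a diamond, unrelated to each member of $\cD$, such that $\cD\cup\{D\}$ is a family.
Then $V:=\gamma_D(\ker L\cap X_\cD)$ is closed and has finite codimension in $\cH_D$.
Moreover, there is a diamond $D'\subset D$ such that $\cD\cup\{D'\}$ is free for $L$.
\end{lemma}

\begin{proof}
Choose a bounded extension operator $\cH_D\to\cH$ with values supported in a disc slightly larger than the base of $D$.
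For $b\in\cH_D$, let $v_b\in\ker L$ have the extension of $b$ as its data at the time of this base.
By Lemma~\ref{lem:cauchy}(3), the map $b\mapsto\gamma_\cD v_b$ is compact.
With $R$ as in the proof of Lemma~\ref{lem:equiv}, we have $v_b-R\gamma_\cD v_b\in\ker L\cap X_\cD$.
Thus $V$ contains the range of $b\mapsto b-\gamma_DR\gamma_\cD v_b$, which is a compact perturbation of the identity.
This proves the first statement.

Let $d$ be the codimension of $V$. Choose diamonds $D_0,\dots,D_d$ with disjoint closures, whose bases lie in the base of $D$.
The restriction maps $\cH_D\to\cH_{D_k}$ are onto. So the restriction $V\to\cH_{D_k}$ has a range of finite codimension,
which is therefore closed. Suppose that none of these $d+1$ maps is onto. Then for each $k$ there is a nonzero functional on $\cH_D$
which vanishes on $V$ and depends only on the restriction to the base of $D_k$.
These functionals are linearly independent, contrary to the definition of $d$.
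Hence $V\to\cH_{D_k}$ is onto for some $k$, and $\cD\cup\{D_k\}$ satisfies (b).
\end{proof}

The birth and the death of a bubble occur at points which we cannot choose independently.
For this pair of points we use symmetry. Let $R_\theta$ be the rotation of $\R^2$ by the angle $\theta$ about $x_*$,
and let $\widehat R_\theta$ be the rotation of $\R^3$ by $\theta$ about some fixed axis.

\begin{lemma}\label{lem:pair}
Let $D((t_*,x_*),4\rho)$ be a diamond, and put $D_\pm:=D((t_*\pm\rho,x_*),\rho/4)$.
Let $L=\Box+A^\alpha\partial_\alpha+A$ have coefficients in $C^\infty_c$ and commute with the maps
$v\mapsto\widehat R_\theta^{-1}v(t,R_\theta x)$. Then $\{D_-,D_+\}$ is free for $L$.
\end{lemma}

\begin{proof}
We use coordinates in which $(t_*,x_*)=0$ and $\rho=1$. Let $B:=\overline{B(0,1/4)}$.
The diamonds $D_\pm$ are unrelated, so $V:=\gamma_{D_+}(\ker L\cap X_{\{D_-\}})$ is closed by Lemma~\ref{lem:add}.
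It suffices to show that a functional $\ell$ on $\cH_{D_+}$ which vanishes on $V$ is zero.

If $Lv=0$, with $v$ smooth and compactly supported in $x$, and if $\psi$ is a distribution solving the adjoint equation $L^*\psi=0$, then
\[
\Omega(v,\psi):=\langle\partial_tv+A^0v,\psi\rangle-\langle v,\partial_t\psi\rangle
\]
does not depend on $t$. We regard $\ell$ as a pair of distributions supported in $B$.
Choose $\psi[1]$, also supported in $B$, so that $\Omega(v,\psi)=\ell(\gamma_{D_+}v)$.
If $v[-1]$ is supported outside $B$, then $v\in X_{\{D_-\}}$ and $\Omega(v,\psi)=0$.
Therefore $\psi[-1]$ is supported in $B$ as well.

Every light ray misses $\{1\}\times B$ or $\{-1\}\times B$. By propagation of singularities
(see Appendix~\ref{sec:cauchy}), $\psi$ is smooth. By finite speed of propagation from the times $\pm1$,
we have $\psi=0$ for $|t|\le2$ and $r>\frac54$.
The operator $L^*$ has the same symmetry as $L$. Hence each Fourier coefficient
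\[
\psi_k(t,r):=\int_0^{2\pi}e^{-ik\theta}\widehat R_\theta^{-1}\psi(t,r\cos\theta,r\sin\theta)\ud\theta
\]
solves a linear system with principal part $\partial_t^2-\partial_r^2$ and coefficients which are smooth for $r>0$.
Its Cauchy data on $\{r=\frac32,\ |t|\le2\}$ vanish. Uniqueness for this system, with $r$ as the evolution variable,
gives $\psi_k=0$ for $0<r\le\frac32$ and $|t|\le\frac12+r$.
Thus $\psi=0$ for $|t|<\frac12$. It follows that $\psi=0$ and $\ell=0$.
\end{proof}

\subsection{The nonlinear correction}

\begin{lemma}\label{lem:nonlin}
Let $U\in\np+X$, let $\cD$ be free for $L_U$, and let $\eta>0$.
Let $V\in\np+X$ and $F\in Y$ satisfy $\cP(V)=F$ in $\cD$. If
$\|V-U\|_X+\|F-\cP(U)\|_Y$ is small enough, then there exists $W\in V+X_\cD$ such that
\[
\cP(W)=F,\qquad\|W-U\|_X<\eta,
\]
and $\cD$ is free for $L_W$.
\end{lemma}

\begin{proof}
Let $R:Y_\cD\to X_\cD$ be a bounded right inverse of $L_U$. After decreasing $\eta$, we have
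$\|(L_W-L_U)R\|\le\frac12$ whenever $\|W-U\|_X<\eta$.
For such $W$ the operator $L_WR$ is invertible on $Y_\cD$, so $\cD$ is free for $L_W$.
The map
\[
G\mapsto G-\cP(V+RG)+F
\]
sends $Y_\cD$ to itself. If $\|V-U\|_X<\eta/2$, it has Lipschitz constant at most $\frac12$
on the closed ball of radius $\eta/(2\|R\|)$. Its value at $0$ is $F-\cP(V)$, which is as small as we wish.
So it has a fixed point $G$ in this ball, and we take $W:=V+RG$.
\end{proof}

\section{Insertion of a bubble}\label{sec:insert}

\begin{definition}
A \emph{configuration} consists of a finite set $S\subset(0,1)\times\R^2$ and a bounded map
$U:(I\times\R^2)\setminus S\to\R^3$ with the following properties.
\begin{enumerate}
\item[(C1)] $(1-\zeta)(U-\np)\in X$ for every $\zeta\in C_c^\infty$ equal to $1$ near $S$.
\item[(C2)] $\inf|U|>\frac12$, and $\cP(U)=0$ outside $S$.
\item[(C3)] There are a family $\cD$ of diamonds centred at the points of $S$, and a map $\widetilde U\in\np+X$
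equal to $U$ outside a compact subset of $\cD$, such that $\cD$ is free for $L_{\widetilde U}$.
\end{enumerate}
\end{definition}

The choice of $\widetilde U$ in (C3) does not matter, since freeness does not depend on the coefficients inside $\cD$.
By (C1) we may choose $\widetilde U$ equal to $U$ outside an arbitrarily small neighbourhood of $S$.
By Lemma~\ref{lem:replace} we may then take the diamonds arbitrarily small.

From now on, $M^\mu$ denotes the map of Section~\ref{sec:scale} for $Z=\R\setminus(-1,1)$.
Its singular points are $(\pm1,0)$. We decompose it as
\[
M^\mu=\np+m^\mu+d^\mu,\qquad d^\mu:=\chi(2r)(M^\mu-\np).
\]
By Proposition~\ref{prop:axis}, $d^\mu$ is supported in the cylinder $\{|t|\le2,\ r\le1\}$.
The function $m^\mu$ is smooth, vanishes for $r\le\frac12$, and tends to $0$ in $C^\infty$ as $\mu\to0$.
By \eqref{eq:density} and \eqref{eq:ball},
\begin{equation}\label{eq:d}
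|d^\mu|\le2,\qquad\sup_t\|\partial d^\mu(t)\|_{L^2}\le C,
\end{equation}
with $C$ independent of $\mu$.

\begin{proposition}\label{prop:insert}
Let $(U,S)$ be a configuration, let $O\subset(0,1)\times\R^2$ be open and nonempty, and let $\eta>0$.
There exist a diamond $D=D(z_*,4\rho)$ with closure in $O\setminus S$, a number $\mu\in(0,1]$,
a positive multiple $\Lambda$ of a rotation of $\R^3$, and $v\in X$, with the following properties.
The function $v$ vanishes near $S$ and $\|v\|_X<\eta$. The map
\[
U'(z):=U(z)+v(z)+\Lambda d^\mu\Big(\frac{z-z_*}\rho\Big)
\]
equals $\Lambda M^\mu((z-z_*)/\rho)$ in $D$. Finally, $(U',S\cup\{(t_*\pm\rho,x_*)\})$ is a configuration.
\end{proposition}

\begin{proof}
\emph{Step 1: choice of the place.}
Take a point of $O$ which is not on the light cone of any point of $S$.
Choose the diamonds in (C3), and a diamond centred at this point, so small that Lemma~\ref{lem:add} applies.
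Write $U_1:=\widetilde U$. We obtain a diamond $D_1$ with closure in $O$ such that
$\cD\cup\{D_1\}$ is free for $L_{U_1}$. Let $z_*=(t_*,x_*)$ be its centre.
The function $F:=\cP(U_1)$ has compact support in $\cD$.

\emph{Step 2: making the solution constant near $z_*$.}
The pairs $(b_0,b_1)\in\cH$ such that $b_0$ is constant and $b_1=0$ near $x_*$ form a dense subspace of $\cH$.
Indeed, a functional which vanishes on them is an element of $H^{-2}\times H^{-1}$ supported at $x_*$.
In dimension two, such an element has the form $(c\,\delta_{x_*},0)$. Testing it on a function which is
a nonzero constant near $x_*$ gives $c=0$.

By Lemma~\ref{lem:cauchy}(1) and the inverse function theorem, there is therefore $W\in\np+X$,
arbitrarily close to $U_1$, such that $\cP(W)=F$ and $W[t_*]=(p,0)$ near $x_*$ for some $p\in\R^3$.
Let $\zeta$ be a cut-off function equal to $1$ on $D_1$ and to $0$ on $\cD$. We apply Lemma~\ref{lem:nonlin}
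to the family $\cD\cup\{D_1\}$ and the map $V=U_1+\zeta(W-U_1)$.
We obtain $U_2$, arbitrarily close to $U_1$, such that
\[
\cP(U_2)=F,\qquad U_2=U_1\text{ in }\cD,\qquad U_2=W\text{ in }D_1,
\]
and $\cD\cup\{D_1\}$ is free for $L_{U_2}$. We may assume that $|p|>\frac12$.
By Lemma~\ref{lem:cauchy}(2), $U_2=p$ on $D(z_*,5\rho)\subset D_1$ for some $\rho>0$.
Put $D:=D(z_*,4\rho)$. By Lemma~\ref{lem:replace}, $\cD\cup\{D\}$ is free for $L_{U_2}$.

\emph{Step 3: gluing in the model.}
Choose $\Lambda$ with $\Lambda\np=p$, and write $y:=(z-z_*)/\rho$.
Let $\xi\in C_c^\infty(D(z_*,5\rho))$ be radial about $x_*$ and equal to $1$ on $D$. Set
\[
V:=U_2+\xi\,\Lambda m^\mu(y),\qquad F':=F+\one_D\,\cP(V).
\]
In $D$ we have $V=\Lambda(M^\mu-d^\mu)(y)$. By \eqref{eq:cylinder}, $\one_D\cP(V)$ is a smooth function supported in the cylinder
$\Gamma:=\{|t-t_*|\le2\rho,\ |x-x_*|\le\rho\}$, which is a compact subset of $D$.
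We have $\cP(V)=F'$ in $\cD\cup\{D\}$. As $\mu\to0$ with $\rho$ fixed, $V\to U_2$ in $X$ and $F'\to F$ in $Y$.
For small $\mu$, Lemma~\ref{lem:nonlin} gives $U_3$, arbitrarily close to $U_2$, such that
\[
\cP(U_3)=F',\qquad U_3=U_1\text{ in }\cD,\qquad U_3=V\text{ in }D,
\]
and $\cD\cup\{D\}$ is free for $L_{U_3}$. Let $v:=U_3-U_1$, and define $U'$ as in the statement.

Then $U'=U$ in $\cD$ and $U'=\Lambda M^\mu(y)$ in $D$. Outside the union of $\Gamma$ and a compact subset of $\cD$,
we have $U'=U_3$ and $F'=0$. Hence (C1) holds for $U'$, and so does (C2) if $v$ is small enough.

\emph{Step 4: verification of (C3).}
Let $D_\pm$ be as in Lemma~\ref{lem:pair}. Let $\zeta'\in C_c^\infty(D_-\cup D_+)$ be radial about $x_*$
and equal to $1$ near the two centres. The map
\[
\widehat M:=p+(1-\zeta')(\Lambda M^\mu(y)-p)
\]
is smooth on $D(z_*,5\rho)$. It satisfies $\widehat M(t,R_\theta x)=\widehat R_\theta\widehat M(t,x)$,
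where $\widehat R_\theta$ is the rotation about $p$.
Let $U_4\in\np+X$ be equal to $\widehat M$ in $D$ and to $U_3$ elsewhere.
Since $U_4=U_3$ outside $D$, the family $\cD\cup\{D\}$ is free for $L_{U_4}$.
In $D$ this operator coincides with $\Box-\xi N'(\widehat M)$, to which Lemma~\ref{lem:pair} applies.
By Lemma~\ref{lem:replace}, the family $\cD\cup\{D_-,D_+\}$ is free for $L_{U_4}$.
Finally, $U_4=U'$ outside a compact subset of this family.
\end{proof}

\section{Iteration and conclusion}\label{sec:conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
We may assume that $K\ne\emptyset$. Fix $0<\tau<\min K$ and a small number $\eta>0$.

\emph{Step 1: the sequence.}
Let $U_0$ be the map $u^{\mu,0}$ of Section~\ref{ssec:extension} for $Z=[\tau,\infty)$,
with $\mu$ so small that $E(U_0(0))<4\pi+\varepsilon/2$. Let $S_0:=\{(\tau,0)\}$.
Since a single diamond is free, $(U_0,S_0)$ is a configuration.

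Let $(O_n)_{n\ge1}$ enumerate the open space-time balls with rational centre and radius which are contained in
$(\tau,1)\times\R^2$ and meet $K\times\R^2$. We construct configurations $(U_n,S_n)$ and diamonds
$D_n=D((t_n,x_n),4\rho_n)\subset O_n$ such that the intervals $J_n:=[t_n-4\rho_n,t_n+4\rho_n]$
are disjoint from each other and from $K$. Suppose that this has been done up to the index $n-1$. The open set
\[
O_n\setminus\big((K\cup J_1\cup\dots\cup J_{n-1})\times\R^2\big)
\]
is nonempty, because $K$ is nowhere dense and lies at positive distance from $J_1\cup\dots\cup J_{n-1}$.
We apply Proposition~\ref{prop:insert} with this set and with $2^{-n}\eta$ in place of $\eta$. This gives
\[
U_n=U_{n-1}+v_n+d_n,\qquad\|v_n\|_X<2^{-n}\eta,
\]
where $d_n$ is supported in $D_n$. In $D_n$ we have $U_n=|p_n|M_n$. Here $M_n$ is a translated, rescaled and
rotated copy of one of the maps $M^\mu$, and $p_n=(U_{n-1}+v_n)(t_n,x_n)$.

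Since $X$ embeds in $L^\infty$, it follows by induction that $\big||U_n|-1\big|\le C\eta\le\frac14$.
The energy is scale invariant, so \eqref{eq:d} gives
\begin{equation}\label{eq:dn}
|d_n|\le C,\qquad\|\partial d_n(t)\|_{L^2}\le C\one_{J_n}(t).
\end{equation}

\emph{Step 2: the energy.}
Let $u_n:=U_n/|U_n|$. Put $I_0:=[0,\tau)$, $x_0:=0$, and $I_k:=(t_k-\rho_k,t_k+\rho_k)$ for $k\ge1$.
We claim that $u_n$ solves \eqref{eq:wm} and that
\[
\partial_t\Big(e(u_n)-4\pi\sum_{k=0}^n\one_{I_k}(t)\,\delta_{x_k}\Big)=\dv(\partial_tu_n\cdot\nabla u_n)
\qquad\text{in }(0,1)\times\R^2.
\]
Both statements are local. Outside $S_n$ the sum is locally independent of time, and we apply Lemma~\ref{lem:cauchy}(4).
Near a point of $S_n$, all the corrections made after the creation of this point vanish, and we apply Lemma~\ref{lem:model}(3).

Consequently $E(u_n(t))-4\pi\sum_k\one_{I_k}(t)$ is constant almost everywhere.
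The energy is continuous at $t=0$, so the constant is $E(u_n(0))-4\pi$. Since the intervals $I_k$ are disjoint,
\begin{equation}\label{eq:En}
E(u_n(t))\le E(u_n(0))\qquad\text{for almost every }t\in I.
\end{equation}

\emph{Step 3: the limit.}
Let $U:=U_0+\sum v_n+\sum d_n$ and $u:=U/|U|$. The first series converges in $X$.
The terms of the second one satisfy \eqref{eq:dn}, with disjoint intervals $J_n\subset I$.
Therefore $\partial u\in L^\infty_tL^2_x$, $u_n\to u$ almost everywhere, and $\partial u_n\to\partial u$ in $L^2(I\times\R^2)$.
So $u$ is a weak wave map.

For $t<\tau$ we have $U=U_0+\sum v_n$. Hence $(u(0)-\np,\partial_tu(0))\in\cH$ and $E(u_n(0))\to E(u(0))$.
Moreover, $E(u(0))<4\pi+\varepsilon$ if $\eta$ is small.
From \eqref{eq:En} we get $E(u(t))\le E(u(0))$ for almost every $t$, and then for every $t$ by weak continuity.

\emph{Step 4: the singular set.}
In $D_n$ we have $U=|p_n|M_n+\sum_{k>n}v_k$. Therefore
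\[
\|u-M_n\|_{L^\infty(D_n)}+\|\one_{D_n}\partial(u-M_n)\|_{L^\infty_tL^2_x}\le C2^{-n}.
\]
By Lemma~\ref{lem:model}(4), $M_n$ has a bubbling point in $D_n$.
Let $z\in K\times\R^2$. Every neighbourhood of $z$ contains $O_n$, and hence $D_n$, for infinitely many $n$.
Thus $\Theta_u(z)\ge4\pi$, and the essential range of $u$ on this neighbourhood is dense in $\Sp^2$.
Since the essential range is closed, $z$ is a bubbling point.
\end{proof}

\appendix

\section{Upper bounds for the concentration set}\label{sec:upper}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
(1) By weak continuity, $t\mapsto E(u(t))$ is lower semicontinuous. It is therefore continuous outside a meagre set.
At a point of continuity $t_0$ we have $\partial u(t)\to\partial u(t_0)$ strongly in $L^2$ as $t\to t_0$.
Hence $\Theta_u(t_0,x_0)=0$ for every $x_0$.

(2) Let $z_0=(t_0,x_0)$ and $\theta:=\Theta_u(z_0)>0$. For small $\rho$ and $|t-t_0|<\rho$, the function
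\[
\phi(t,x):=\chi\big((|x-x_0|+t-t_0)/\rho\big)
\]
is smooth and satisfies $\partial_t\phi=-|\nabla\phi|$. Since $|\partial_tu\cdot\nabla u|\le e(u)$,
the local energy inequality shows that $\int e(u)\phi\ud x$ agrees almost everywhere with a nonincreasing function of $t$.
By the definition of $\theta$ and lower semicontinuity, $E(u(t);B(x_0,\rho/2))>\theta/2$ on some open subinterval of
$(t_0-\rho/2,t_0+\rho/2)$. Therefore $E(u(t);B(x_0,3\rho))\ge\theta/2$ for almost every $t\in(t_0-\rho,t_0-\rho/2)$, and
\[
\rho^{-1}\int_{|z-z_0|<4\rho}e(u)\ud z\ge\theta/4 .
\]
For any nonnegative $e\in L^1(\R^3)$, the set of points $z_0$ where
$\limsup_{\rho\to0}\rho^{-1}\int_{|z-z_0|<\rho}e\ud z>0$ has zero one-dimensional Hausdorff measure,
see \cite[Section 2.4.3]{EG}. This completes the proof.
\end{proof}

\section{Local theory in $H^2\times H^1$}\label{sec:cauchy}

We use two classical results. The first is the inequality of Strichartz \cite{Str},
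\[
\|e^{\pm it|\nabla|}h\|_{L^6(\R^{1+2})}\le C\|h\|_{\dot H^{1/2}(\R^2)}.
\]
Together with the energy estimate, Duhamel's formula and the embedding $H^{1/2,6}(\R^2)\subset L^\infty$, it gives
\begin{equation}\label{eq:strichartz}
\sup_{t\in J}\|v[t]\|_{\cH}+\|\partial v\|_{L^6(J;L^\infty)}\le C\big(\|v[t_0]\|_{\cH}+\|\Box v\|_{L^1(J;H^1)}\big)
\end{equation}
for every interval $J\subset I$ and every $t_0\in J$.

The second is propagation of singularities for systems with scalar principal part, see \cite{De}.
Let $\psi$ be a distribution solving $(\Box+A^\alpha\partial_\alpha+A)\psi=0$, where the matrix coefficients are smooth.
Then the wave front set of $\psi$ is a union of null bicharacteristics. In particular, $\psi$ is smooth near $z$
if every light ray through $z$ contains a point near which $\psi$ vanishes.

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
By \eqref{eq:strichartz}, $X$ is a Banach space on which multiplication by smooth cut-off functions is bounded.
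Approximating $v[0]$ and $\Box v$, we see that $C_c^\infty(I\times\R^2)$ is dense in $X$.

Each component of $N(U)$ is a sum of terms $c(U)\,\partial U\,\partial U$, where $c$ is smooth with bounded derivatives.
The map $U\mapsto c(U)-c(\np)$ is smooth from $\np+H^2$ to $H^2$, and multiplication is bounded from $H^2\times H^1$ to $H^1$.
Furthermore,
\[
\|\partial v\,\partial w\|_{H^1}\le C\big(\|\partial v\|_{L^\infty}\|w[t]\|_{\cH}+\|v[t]\|_{\cH}\|\partial w\|_{L^\infty}\big).
\]
It follows that $\cP$ is of class $C^1$ and that, for every interval $J\subset I$,
\[
\|(L-\Box)v\|_{L^1(J;H^1)}\le C_L|J|^{5/6}\Big(\sup_{t\in J}\|v[t]\|_{\cH}+\|\partial v\|_{L^6(J;L^\infty)}\Big).
\]

(1) By this bound and \eqref{eq:strichartz}, the Cauchy problem for $L$ is solved by a Neumann series
on every interval of a fixed small length. Finitely many such intervals cover $I$.

(2) In $D$ we have $|\Box v|\le m(t)(|v|+|\partial v|)$ with $m\in L^1(I)$.
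The same bound holds for $v=U-V$, with $m=C(1+\|\partial U\|_{L^\infty}^2+\|\partial V\|_{L^\infty}^2)$.
The energy estimate on cones and Gronwall's lemma give $v=0$ in $D$.

(3) Suppose first that the coefficients are smooth. Then $v$ is smooth near the closed base of $D$,
by propagation of singularities. By the closed graph theorem, the map $v[t_0]\mapsto\gamma_Dv$ is bounded
with values in $H^3\times H^2$ of the base, so it is compact with values in $\cH_D$.
If $L=L_U$, take $U_k\in\np+C_c^\infty(I\times\R^2)$ converging to $U$ in $X$. Then $L_{U_k}\to L_U$ in operator norm.
By (1), the solution operators also converge in norm, and a norm limit of compact operators is compact.

(4) Take $U_k$ as above and put $u_k:=U_k/|U_k|$. On compact subsets of the open set,
$u_k\to u$ uniformly and $\partial u_k\to\partial u$ in $L^\infty_tL^2_x$.
By \eqref{eq:cylinder}, $\Box u_k+q(u_k)u_k\to0$ there in $L^1_tL^2_x$. We also have
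\[
\partial_te(u_k)-\dv(\partial_tu_k\cdot\nabla u_k)=(\Box u_k+q(u_k)u_k)\cdot\partial_tu_k .
\]
Letting $k\to\infty$ gives \eqref{eq:wm} and \eqref{eq:lei}.
\end{proof}

\end{document}
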